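\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\csup}{c^{\sup}}

\title{The asymptotics of Pach's selection constant and of the minimum solid angle in a simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Pach, from any $d+1$ finite sets in $\R^d$ one can select a fraction $c_d>0$ of each so that all simplices with one vertex in each selected subset have a common point. The best previous bounds on the optimal constant were $2^{-O(d^2\log d)}\le c_d\le e^{-(1/2-o(1))d\ln d}$. We improve both bounds and show that
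\[
c_d=\left(\frac{e+o(1)}{2\pi d}\right)^{d/2}.
\]

The upper bound comes from an inequality for Gaussian measures of simplicial cones. The same inequality shows that every $d$-simplex has a solid angle at most $\sqrt{2e}+o(1)$ times that of the regular simplex. For the lower bound, we replace the hypergraph density arguments of earlier proofs by estimates of determinants in radial isotropic position. The lower bound also holds for Borel probability measures.
\end{abstract}

\section{Introduction}

This paper concerns the dependence on the dimension in Pach's selection theorem. Given sets $Y_1,\dots,Y_{d+1}\subseteq\R^d$, we call $\conv\{y_1,\dots,y_{d+1}\}$ a \emph{$(Y_1,\dots,Y_{d+1})$-simplex} if $y_i\in Y_i$ for all $i$. Degenerate simplices are allowed.

\begin{theorem}[Pach~\cite{pach}]\label{t:pach}
For each $d\ge1$ there is $c_d>0$ such that any $N$-element sets $X_1,\dots,X_{d+1}\subset\R^d$ have subsets $Y_i\subseteq X_i$ with $|Y_i|\ge c_dN$ for which all $(Y_1,\dots,Y_{d+1})$-simplices have a point in common.
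\end{theorem}

Let $\csup_d$ be the supremum of the admissible values of $c_d$. It is itself admissible, because each input offers only finitely many choices of subsets. Pach's proof gives a triply exponentially small lower bound on $\csup_d$. Karasev, Kyn\v{c}l, Pat\'ak, Pat\'akov\'a and Tancer~\cite{kkppt} proved that
\[
2^{-2^{d^2+3d}}\le\csup_d\le e^{-(1/2-o(1))d\ln d},
\]
and Fox, Pach and Suk~\cite{fps} raised the lower bound to $2^{-O(d^2\log d)}$. To our knowledge these are the best bounds so far. They leave a gap of a factor of order $d$ in the exponent. We close this gap, and we determine the second term of the exponent as well.

\begin{theorem}\label{t:main}
The constant in Pach's theorem satisfies
\begin{enumerate}
\item[{\rm(1)}] $\displaystyle \csup_d\le u_d:=\sqrt{d+1}\left(\frac{e}{2\pi(d+1)}\right)^{d/2}$ for every $d\ge1$, and
\item[{\rm(2)}] $\displaystyle \csup_d\ge e^{-o(d)}\left(\frac{e}{2\pi d}\right)^{d/2}$ as $d\to\infty$.
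\end{enumerate}
In particular, $\sqrt d\,(\csup_d)^{1/d}$ converges to $\sqrt{e/(2\pi)}$.
\end{theorem}

For part (1) we follow the plan of~\cite{kkppt}: take a rotationally symmetric distribution of points, confine the sets $Y_i$ to the corner regions of a simplex, and show that one of these regions is small. The estimate in the last step is new. It uses Jensen's inequality and the matrix-tree theorem where~\cite{kkppt} uses the spherical Blaschke--Santal\'o inequality.

Part (2) is the main contribution. We regard the points as unit vectors in $\R^{d+1}$, put them in Forster's radial isotropic position~\cite{forster}, and group them into small clusters. We then choose one cluster from each $X_i$ so that random representatives have a large determinant. This step combines a rearrangement inequality with a variant of Gurvits' bound on mixed discriminants~\cite{gurvits}. Finally, we find $Y_i$ near the $i$th representative, in a random translate of a simplex spanned by the other $d$ representatives.

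Section~\ref{s:angle} proves the inequality for cones and applies it to solid angles. Section~\ref{s:corner} gives two facts on corner regions. Parts (1) and (2) of Theorem~\ref{t:main} are proved in Sections~\ref{s:upper} and~\ref{s:lower}.

\subsubsection*{Other selection theorems}

The first selection lemma of Boros and F\"uredi~\cite{bf} and B\'ar\'any~\cite{barany} provides a point in a positive fraction of the simplices spanned by a finite set. Building on work of Gromov~\cite{gromov}, Karasev~\cite{karasev} showed that some point lies in a fraction $\alpha=1/(d+1)!$ of the $(X_1,\dots,X_{d+1})$-simplices.

The proofs of Theorem~\ref{t:pach} in~\cite{pach,kkppt,fps} all fix such a point first. They then look for a complete $(d+1)$-partite subhypergraph in the hypergraph of simplices that contain it. In~\cite{fps} this costs a factor $\alpha^{d+1}$, among others. The later density theorems for semialgebraic hypergraphs of Rubin~\cite{rubin} and of Tidor and Yu~\cite{ty} have $\alpha^d$ in its place, so they still lead to an exponent of order at least $d^2\log d$. Our proof does not use the first selection lemma, and it chooses the common point last.

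\subsubsection*{Measure version}

It is shown in~\cite[Section~6]{kkppt} that lower bounds on $\csup_d$ carry over to measures. Thus Theorem~\ref{t:main} has the following consequence, for which we give a short derivation in Section~\ref{s:measure}.

\begin{corollary}\label{c:measure}
For any Borel probability measures $\mu_1,\dots,\mu_{d+1}$ on $\R^d$ there are closed sets $Z_i$ with $\mu_i(Z_i)\ge\csup_d=\bigl(\frac{e+o(1)}{2\pi d}\bigr)^{d/2}$ such that all $(Z_1,\dots,Z_{d+1})$-simplices have a point in common.
\end{corollary}

Throughout the paper, $n:=d+1$. We write $|x|$ for the Euclidean norm, $B$ for the closed unit ball of $\R^n$, and $\beta_k$ for the volume of the unit ball of $\R^k$. For symmetric matrices, $P\preceq Q$ means that $Q-P$ is positive semidefinite.

\section{The minimum solid angle in a simplex}\label{s:angle}

The \emph{solid angle} of a $d$-simplex at a vertex is the fraction of a small ball around the vertex that lies in the simplex. Equivalently, it is the standard Gaussian measure $\gamma$ of the tangent cone at that vertex, translated to the origin.

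\begin{theorem}\label{t:angle}
The geometric mean of the $d+1$ solid angles of any $d$-simplex is at most $u_d$. Hence so is the minimum solid angle.
\end{theorem}

The previous bound on the minimum solid angle was $e^{-(1/2-o(1))d\ln d}$~\cite{kkppt}. By a formula of Rogers~\cite{rogers} (see~\cite[Section~2]{kkppt}), the solid angle of the regular simplex is
\[
\rho_d=(1+o(1))\frac{\sqrt{d+1}}{\sqrt2\,e}\left(\frac{e}{2\pi d}\right)^{d/2}.
\]
So $u_d=(\sqrt{2e}+o(1))\rho_d$, and Theorem~\ref{t:angle} is tight up to an absolute constant factor.

We will use the following standard fact twice.

\begin{lemma}\label{l:perron}
If a square matrix has positive off-diagonal entries and zero column sums, then its kernel is spanned by a single vector with positive coordinates.
\end{lemma}

\begin{proof}
Adding $tI$ with $t$ large gives a positive matrix with the positive left eigenvector $\one=(1,\dots,1)$ for the eigenvalue $t$. By the Perron--Frobenius theorem, this eigenvalue is simple and has a positive right eigenvector.
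\end{proof}

For the application to Pach's theorem we need to allow cones with an arbitrary common apex.

\begin{proposition}\label{p:gauss}
Let $\ell_1,\dots,\ell_n$ be linear functionals on $\R^d$ with sum zero, any $d$ of which are linearly independent. Let $p\in\R^d$ and
\[
C_i:=\{x\in\R^d:\ell_j(x-p)\ge0\text{ for all }j\ne i\}.
\]
Then $\prod_{i=1}^n\gamma(C_i)^{1/n}\le u_d$.
\end{proposition}

\begin{proof}
Let $\varphi$ be the Gaussian density, and let $\E_i$ denote expectation with respect to $\gamma$ conditioned on $C_i$. Put $b_i:=\E_ix$ and $m_{ij}:=\ell_j(b_i-p)>0$ for $j\neq i$. The number $J:=|\det(\ell_j)_{j\ne i}|$ does not depend on $i$, and
\[
g_i(x):=J\prod_{j\ne i}m_{ij}^{-1}e^{-\ell_j(x-p)/m_{ij}}
\]
is a probability density on $C_i$. Thus $\E_i(g_i/\varphi)=1/\gamma(C_i)$. Jensen's inequality and $\E_i|x|^2\ge|b_i|^2$ give
\[
-\ln\gamma(C_i)\ge\E_i\ln g_i-\E_i\ln\varphi\ge\ln J-\sum_{j\ne i}\ln m_{ij}-d+\frac d2\ln(2\pi)+\frac{|b_i|^2}2.
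\]
Set $R^2:=\frac1n\sum_i|b_i|^2$ and $m:=\prod_{i}\prod_{j\ne i}m_{ij}^{1/n}$. Averaging over $i$, we obtain
\begin{equation}\label{e:jensen}
\prod_i\gamma(C_i)^{1/n}\le\frac mJ\,(2\pi)^{-d/2}e^{d-R^2/2}.
\end{equation}

Next we bound $m/J$ by the volume of $\Delta:=\conv\{b_1,\dots,b_n\}$. The matrix $(-\ell_j(b_i-p))_{i,j}$ is the Laplacian of the complete directed graph on $[n]$ with weights $m_{ij}$. By the directed matrix-tree theorem, for each $k$ we have
\[
J\,\bigl|\det(b_i-p)_{i\ne k}\bigr|=\sum_T\prod_{(i,j)\in T}m_{ij},
\]
where $T$ runs over the spanning trees directed towards the root $k$. Lemma~\ref{l:perron}, applied to the matrix whose $i$th column is $(\ell_j(b_i-p))_j$, shows that $p\in\Delta$. Hence the left-hand sides add up to $J\,d!\Vol(\Delta)$. There are $n^d$ rooted trees on $[n]$, and by symmetry each of the $nd$ arcs belongs to a fraction $1/n$ of them. The inequality of arithmetic and geometric means (AM--GM) therefore gives $J\,d!\Vol(\Delta)\ge n^dm$.

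Let $\bar b$ be the mean of the points $b_i$. By AM--GM for eigenvalues and the bound $t\le e^{t-1}$,
\[
(d!\Vol(\Delta))^2=n\det\sum_i(b_i-\bar b)(b_i-\bar b)^T\le n\left(\frac{nR^2}d\right)^d\le n^{d+1}e^{R^2-d}.
\]
So $m/J\le n^{(1-d)/2}e^{(R^2-d)/2}$. Substituting this into~\eqref{e:jensen} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:angle}]
Take $p=0$ and let $\ell_j$ be the linear part of the $j$th barycentric coordinate of the simplex. Then $\gamma(C_i)$ is the solid angle at the $i$th vertex, and Proposition~\ref{p:gauss} applies.
\end{proof}

\section{Corner regions}\label{s:corner}

Let $\alpha_1,\dots,\alpha_n$ be the barycentric coordinates with respect to a nondegenerate $d$-simplex. Its $i$th \emph{corner region} is $\{x:\alpha_j(x)\le0\text{ for all }j\ne i\}$. Call a finite subset of $\R^d$ \emph{generic} if any $d+1$ or fewer of its points are affinely independent, and the affine hulls of any $d+1$ disjoint subsets of size at most $d$ have empty intersection. This is condition (G) of~\cite{kkppt}; it fails only on a set of configurations of measure zero. The upper bound relies on the following result.

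\begin{lemma}[{\cite[Lemmas 13 and 15]{kkppt}}]\label{l:necessary}
Let $Y_1,\dots,Y_n\subset\R^d$ be disjoint finite sets of size at least $d+1$ with generic union, and suppose that all $(Y_1,\dots,Y_n)$-simplices have a common point. Then there is a nondegenerate simplex whose $i$th corner region contains all but at most $d$ points of $Y_i$, for every $i$.
\end{lemma}

For the lower bound we need a converse. It is a linear form of~\cite[Lemma~12]{kkppt}. For $z\in\R^n$ let $\bar z$ be the mean of its coordinates, and let
\[
\mathcal K_i:=\{z\in\R^n:\bar z>0\text{ and }z_k<\bar z\text{ for all }k\ne i\}.
\]

\begin{lemma}\label{l:sufficient}
Let $Y_1,\dots,Y_n\subset\R^n$ be nonempty, and let $\Phi\colon\R^n\to\R^n$ be a linear map with $\Phi(Y_i)\subseteq\mathcal K_i$ for all $i$. Then some vector $q$ is a positive linear combination of $y_1,\dots,y_n$ for every choice of $y_i\in Y_i$.
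\end{lemma}

\begin{proof}
Choose $y_i\in Y_i$ and put $z^i:=\Phi y_i$. Lemma~\ref{l:perron} applies to the matrix with columns $\bar z^i\one-z^i$. Let $\lambda$ be a positive vector spanning its kernel. Then $\sum_i\lambda_iz^i=(\sum_i\lambda_i\bar z^i)\one$ is a positive multiple of $\one$. Any linear dependence among the $z^i$ also lies in this kernel. It is therefore a multiple of $\lambda$, and hence zero. So $\Phi$ is invertible, and $q:=\Phi^{-1}\one$ works.
\end{proof}

\section{Upper bound}\label{s:upper}

\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
Fix $d$ and $\zeta>0$, and let each $X_i$ consist of $N$ independent standard Gaussian points. Their union is almost surely generic. Intersections of $d$ halfspaces form a family of finite VC-dimension. By the uniform law of large numbers~\cite{vc}, for all large $N$ we can therefore fix a generic outcome in which $|X_i\cap C|\le(\gamma(C)+\zeta)N$ for every $i$ and every such intersection $C$.

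Take sets $Y_i\subseteq X_i$ of size at least $\csup_dN$ from Theorem~\ref{t:pach}, and a simplex from Lemma~\ref{l:necessary}. Let $p$ be a point of this simplex, and define $\ell_j$ by $\ell_j(x-p)=\alpha_j(p)-\alpha_j(x)$. The $i$th corner region lies in the cone $C_i$ of Proposition~\ref{p:gauss}, and $\gamma(C_i)\le u_d$ for some $i$. For this $i$ we get $\csup_dN\le|Y_i|\le(u_d+\zeta)N+d$. Now let $N\to\infty$ and then $\zeta\to0$.
\end{proof}

\section{Lower bound}\label{s:lower}

All measures in this section, except for uniform distributions on sets of positive volume, are finitely supported. The \emph{second moment matrix} of a probability measure $\nu$ on $\R^n$ is $\Sigma(\nu):=\int xx^T\,d\nu(x)$. If $b$ is the barycenter of $\nu$, then $bb^T\preceq\Sigma(\nu)$.

For positive semidefinite $n\times n$ matrices $P_1,\dots,P_n$, the \emph{mixed discriminant} $D(P_1,\dots,P_n)$ is the coefficient of $x_1\cdots x_n$ in $\det\sum_ix_iP_i$. It is multilinear. If $v_1,\dots,v_n$ are independent random vectors with $\E v_iv_i^T=P_i$, then
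\[
D(P_1,\dots,P_n)=\E\det(v_1,\dots,v_n)^2.
\]
In particular, $D$ is nonnegative and monotone in each argument.

The next three subsections carry out the three steps described in the introduction. They are combined in Subsection~\ref{ss:proof}.

\subsection{Clusters}

We split most of a measure on the sphere into small clusters. The parameter $r$ below records how widely the measure is spread. When $r$ is large the clusters may be light, but this will be offset by a larger determinant. Property (iv) is a form of outlier removal, as studied by Dunagan and Vempala~\cite{dv}. We write $\mu_C$ for $\mu$ conditioned on $C$.

\begin{lemma}\label{l:clusters}
Let $0<\eta<1/3$ and let $n$ be large in terms of $\eta$. For every probability measure $\mu$ on the unit sphere of $\R^n$ there are disjoint subsets $C$ of $\supp\mu$, called clusters, and a number $r\in[\eta,2]$ such that:
\begin{enumerate}[{\rm(i)}]
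\item the clusters have total measure at least $1-1/(2n)$;
\item each cluster $C$ lies in a ball of radius $\eta$, and $\mu(C)\ge n^{-4}(\eta/r)^n$;
\item there is a compact set $U$ of volume $r^n\beta_n$, each point of which is within distance $3\eta$ of the barycenter of some $\mu_C$;
\item $\langle u,x\rangle^2\le n^5\bigl(u^T\Sigma(\mu_C)u+e^{-2n^2}\bigr)$ for every cluster $C$, every $x\in C$ and every unit vector $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a nonempty $X'\subseteq\supp\mu$ minimizing $\ln\Vol(X'+\eta B)-n^3\mu(X')$. All volumes involved lie between $\eta^n\beta_n$ and $2^n\beta_n$, so comparison with the whole support gives $\mu(X')\ge1-n^{-2}\ln(2/\eta)$.

For any $A\subseteq X'$, averaging over centers in $X'+\eta B$ yields a ball of radius $\eta$ that contains a part of $A$ of measure at least $\mu(A)\eta^n\beta_n/\Vol(X'+\eta B)$. Remove such parts from $X'$ one at a time, until the remainder has measure less than $n^{-3}$. Call the removed parts \emph{pieces}, and let $X''$ be their union. Put $U:=X''+\eta B$, and define $r\in[\eta,2]$ by $\Vol(U)=r^n\beta_n$. The minimality of $X'$ gives $\Vol(X'+\eta B)\le e\Vol(U)$. Hence every piece has measure at least $e^{-1}n^{-3}(\eta/r)^n$.

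We now find one cluster in each piece. Let $\nu$ be $\mu$ conditioned on the piece. For a subset $C$ of the piece put
\[
S_C:=e^{-2n^2}I+\sum_{x\in C}\nu(x)xx^T,
\]
and choose $C$ minimizing $\ln\det S_C-n^5\nu(C)$. The first term always lies in $[-2n^3,n]$, so $\nu(C)\ge1-3n^{-2}$. This proves (i) and (ii). The barycenter of $\mu_C$ is within $2\eta$ of every point of the piece, which proves (iii).

Deleting a point $x$ from $C$ changes $\ln\det S_C$ by $\ln(1-\nu(x)x^TS_C^{-1}x)\le-\nu(x)x^TS_C^{-1}x$. So minimality implies $x^TS_C^{-1}x\le n^5$. By the Cauchy--Schwarz inequality, $\langle u,x\rangle^2\le n^5u^TS_Cu$, and (iv) follows.
\end{proof}

\subsection{Choosing clusters with a large determinant}

Call positive semidefinite $n\times n$ matrices $M_1,\dots,M_n$ \emph{balanced} if
\[
\sum_iM_i\preceq I,\qquad \tr M_i\le1\text{ for all }i,\qquad\sum_i\tr M_i\ge n-\tfrac12.
\]

\begin{proposition}\label{p:det}
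For every $\eps>0$ there is $\eta\in(0,1/3)$ such that the following holds for all large $n$. For $i\in[n]$, let $\F_i$ be a finite family of probability measures on $B$, and let $U_i\subset\R^n$ be a compact set of volume $r_i^n\beta_n>0$. Suppose that
\begin{enumerate}[{\rm(a)}]
\item each point of $U_i$ is within distance $3\eta$ of the barycenter of a member of $\F_i$, and
\item there are balanced matrices $M_1,\dots,M_n$ such that $M_i$ is bounded above by a convex combination of the matrices $\Sigma(\nu)$, $\nu\in\F_i$.
\end{enumerate}
Then there are $\nu_i\in\F_i$ with $D(\Sigma(\nu_1),\dots,\Sigma(\nu_n))\ge e^{-\eps n}\prod_ir_i^2$.
\end{proposition}

We need three lemmas. The first is a known rearrangement inequality in the tradition of Macbeath~\cite{macbeath}; see Chen~\cite[(2.15)]{chen}. We recall the argument.

\begin{lemma}\label{l:steiner}
If $U_1,\dots,U_n\subset\R^n$ are compact and $\Vol(U_i)=r_i^n\beta_n>0$, then there are $u_i\in U_i$ with $|\det(u_1,\dots,u_n)|\ge\prod_ir_i$.
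\end{lemma}

\begin{proof}
Passing to convex hulls does not change the maximum of $|\det|$, so assume that the sets are convex. Apply Steiner symmetrization about a hyperplane $w^\perp$ to all of them. If $y_i+t_iw$, with $y_i\perp w$, lies in the $i$th symmetral, then $y_i+(s_i\pm t_i)w\in U_i$ for some $s_i$. The function $\phi(t):=\det(y_i+t_iw)_i$ is linear, so $\phi(t)=\frac12(\phi(s+t)-\phi(s-t))$. Thus symmetrization does not increase the maximum. Repeated symmetrizations bring all the sets arbitrarily close to balls centered at the origin, for which the claim is clear.
\end{proof}

Lemma~\ref{l:steiner} alone does not give Proposition~\ref{p:det}, because moving each $u_i$ by $3\eta$ may make the determinant zero. We use assumption (b) to repair this. The next lemma is a variant of Gurvits' inequality~\cite{gurvits}, and we prove it by his induction. The case $A_i=0$, $\delta=1$ is his bound with $e^{-n}$ in place of $n!/n^n$. What we need is that summands of rank one cause almost no loss.

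\begin{lemma}\label{l:capacity}
Let $A_i,P_i$, $i\in[n]$, be positive semidefinite $n\times n$ matrices, each $A_i$ of rank at most one, and let $0<\delta\le1$. Then
\[
D(A_1+\delta^{-1}P_1,\dots,A_n+\delta^{-1}P_n)\ge e^{-\delta n}\inf_{x_1,\dots,x_n>0}\frac{\det\sum_ix_i(A_i+P_i)}{x_1\cdots x_n}.
\]
\end{lemma}

\begin{proof}
A polynomial is \emph{stable} if it is identically zero or has no zero with all variables in the open upper half-plane $\mathbb H$. Stability is preserved by substituting a real number for a variable, and by differentiating in a direction with nonnegative coordinates; see~\cite[Section~2]{wagner}.

We first show that a stable polynomial $f(a,b)=g(b)+ah(b)$ with nonnegative coefficients satisfies
\begin{equation}\label{e:step}
h(0)+\delta^{-1}g'(0)\ge e^{-\delta}\inf_{x>0}\frac{f(x,x)}x.
\end{equation}
If $g(0)=0$, let $x\to0$. Otherwise all roots of $g=f(0,\cdot)$ are real and negative, so $g(x)\le g(0)e^{xg'(0)/g(0)}$ for $x\ge0$. For $a,b\in\mathbb H$ we have $h(b)/g(b)\ne-1/a$, so $h/g$ has nonpositive imaginary part on $\mathbb H$. Hence $h/g$ is nonincreasing on $[0,\infty)$. It follows that
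\[
\frac{f(x,x)}x\le\left(\frac{g(0)}x+h(0)\right)e^{xg'(0)/g(0)}.
\]
Taking $x=\delta g(0)/g'(0)$, or $x\to\infty$ if $g'(0)=0$, proves~\eqref{e:step}.

The polynomial $f_0:=\det\sum_i(a_iA_i+b_iP_i)$ is stable, has nonnegative coefficients, and has degree at most one in each $a_i$. These properties pass to
\[
f_j:=(\partial_{a_j}+\delta^{-1}\partial_{b_j})f_{j-1}\big|_{a_j=b_j=0},\qquad j=1,\dots,n.
\]
Let $\kappa_j$ be the infimum of $f_j/\prod_{i>j}x_i$ over all substitutions $a_i=b_i=x_i>0$, $i>j$. Applying~\eqref{e:step} to $f_{j-1}$ after such a substitution gives $\kappa_j\ge e^{-\delta}\kappa_{j-1}$. Finally, $\kappa_n$ is the mixed discriminant in the statement and $\kappa_0$ is the infimum.
\end{proof}

Eigenvalues of a symmetric matrix $H$ are listed as $\lambda_1(H)\ge\dots\ge\lambda_n(H)$. Each of them is monotone with respect to $\preceq$.

\begin{lemma}\label{l:ends}
Let $M_1,\dots,M_n$ be balanced, let $x_1\ge\dots\ge x_n>0$, and let $\lambda_j:=\lambda_j(\sum_ix_iM_i)$. Then for every $k\in[n]$,
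\[
\prod_{j\le k}\lambda_j\ge2^{-k}\binom nk^{-1}\prod_{j\le k}x_j\qquad\text{and}\qquad\prod_{j>n-k}\lambda_j\ge2^{-k}\prod_{j>n-k}x_j.
\]
\end{lemma}

\begin{proof}
Let $w_j$ be corresponding orthonormal eigenvectors and $Q_{ji}:=w_j^TM_iw_j$. Then $\lambda=Qx$. The matrix $Q$ is nonnegative, its row and column sums are at most $1$, and its entries add up to at least $n-1/2$.

Subtract from $Q$ a nonnegative combination of permutation matrices, of the largest total weight $t$ that keeps all entries nonnegative. By K\H{o}nig's theorem, the support of the remainder is covered by $n-1$ rows and columns, each with sum at most $1-t$. Thus $n-\frac12-nt\le(n-1)(1-t)$, which means $t\ge\frac12$.

Consequently $\psi(\lambda)\ge\frac12\psi(x)$ for every function $\psi\geq 0$ on the nonnegative orthant that is symmetric, concave, nondecreasing and homogeneous of degree one. The $k$th root of the $k$th elementary symmetric polynomial is such a function. It gives the first inequality, since this polynomial lies between its largest term and $\binom nk$ times that term. The function $\min_{|T|=k}\prod_{j\in T}x_j^{1/k}$ gives the second.
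\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:det}]
Let $\theta\in(0,1/4)$ be small in terms of $\eps$. Choose $c\in(0,1/20)$ such that
\begin{equation}\label{e:c}
4(20c)^\theta<\tfrac\theta2\,24^{-1/\theta},
\end{equation}
and put $\eta:=\theta^2\sqrt c/3$ and $k:=\lceil\theta n\rceil$. For large $n$ we have $k\le2\theta n<n/2$. By (a), $U_i\subseteq2B$, so $r_i\le2$.

Let $D^*$ be the maximum of $D(\Sigma(\nu_1),\dots,\Sigma(\nu_n))$ over $\nu_i\in\F_i$. Assumption (b), Lemma~\ref{l:capacity} with $A_i=0$ and $\delta=1$, and Lemma~\ref{l:ends} for the product of all eigenvalues give $D^*\ge D(M_1,\dots,M_n)\ge(2e)^{-n}\geq 6^{-n}$. So we may assume that $\prod_ir_i^2\ge6^{-n}$. Then $\prod_{i\in T}r_i^2\ge24^{-n}$ for every $T\subseteq[n]$.

For $z\in U_i$ let $b_i(z)$ be a barycenter of a member of $\F_i$ nearest to $z$, with ties broken by a fixed order. Take points $u_i\in U_i$ from Lemma~\ref{l:steiner}. With $z$ uniform in $U_i$, define
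\[
A_i:=b_i(u_i)b_i(u_i)^T,\qquad G_i:=\E\,b_i(z)b_i(z)^T,\qquad K_i:=\E\,zz^T.
\]
Each of $A_i$, $G_i$, $M_i$ is bounded above by a convex combination of the matrices $\Sigma(\nu)$, $\nu\in\F_i$. Hence Lemma~\ref{l:capacity}, with $\delta=\theta$ and $P_i=\theta^2(M_i+G_i)$, gives
\begin{equation}\label{e:reduce}
(1+2\theta)^nD^*\ge e^{-\theta n}\inf_{x_1,\dots,x_n>0}\frac{\det H}{x_1\cdots x_n},\qquad H:=\sum_ix_i(A_i+\theta^2M_i+\theta^2G_i).
\end{equation}
Fix $x$. By relabeling and scaling we may assume that $x_1\ge\dots\ge x_n$ and $x_k=1$. We estimate the eigenvalues of $H$ in three steps.

\smallskip
\emph{Step 1: the extreme eigenvalues.} Lemma~\ref{l:ends} and $\binom nk\le(e/\theta)^k$ give
\begin{equation}\label{e:extreme}
\prod_{j\le k}\lambda_j(H)\prod_{j>n-k}\lambda_j(H)\ge\left(\frac{\theta^5}{4e}\right)^k\prod_{j\le k}x_j\prod_{j>n-k}x_j.
\end{equation}

\emph{Step 2: no middle eigenvalue is very small.} We claim that
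\begin{equation}\label{e:floor}
\lambda_{n-k}(H)\ge\theta^2c.
\end{equation}
Let $G:=\sum_{i\le k}G_i$ and $K:=\sum_{i\le k}K_i$. Since $H\succeq\theta^2G$, it is enough to show that $\lambda_{n-k}(G)\ge c$.

We have $(\det K_i)^{1/n}\ge r_i^2/(n+2)$. Indeed, a volume-preserving linear map makes $K_i$ a scalar matrix, and among sets of given volume the centered ball minimizes $\E|z|^2$. By Minkowski's determinant inequality and AM--GM,
\[
(\det K)^{1/n}\ge\frac1{n+2}\sum_{i\le k}r_i^2\ge\frac k{n+2}\,24^{-n/k}\ge\frac\theta2\,24^{-1/\theta}.
\]
Suppose that $\lambda_{n-k}(G)<c$. By (a), $K\preceq2G+2E$ for some $E\succeq0$ with $\tr E\le9\eta^2k\le9ck$. Write $K$ in an orthonormal eigenbasis of $G$. Its last $k$ diagonal entries add up to at most $20ck$, and its trace is at most $4k\le4(n-k)$. Hadamard's inequality and AM--GM give $\det K\le(20c)^k4^{n-k}\le(4(20c)^\theta)^n$. This contradicts~\eqref{e:c} and proves~\eqref{e:floor}.

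\smallskip
\emph{Step 3: the product of the middle eigenvalues.} Let $H':=\sum_{i\le n-k}\min(x_i,1)\,u_iu_i^T$. The product of its $n-k$ nonzero eigenvalues is $\prod_{k<j\le n-k}x_j$ times the Gram determinant of $u_1,\dots,u_{n-k}$. As $|u_i|\le2$, this Gram determinant is at least $4^{-k}\prod_{i=1}^nr_i^2$. Also $\tr H'\le4n$, so the product of the $k$ largest eigenvalues is at most $(4/\theta)^k$. Therefore
\begin{equation}\label{e:middle}
\prod_{k<j\le n-k}\lambda_j(H')\ge\left(\frac\theta{16}\right)^k\prod_{i=1}^nr_i^2\prod_{k<j\le n-k}x_j.
\end{equation}
Any vectors $u,b$ satisfy $uu^T\preceq(1+\theta)\bigl(bb^T+\theta^{-1}(u-b)(u-b)^T\bigr)$. Hence $H'\preceq(1+\theta)(H+F)$ for some $F\succeq0$ with $\tr F\le9\eta^2n/\theta=\theta^3cn$. The differences $\lambda_j(H+F)-\lambda_j(H)$ are nonnegative and add up to $\tr F$. Using~\eqref{e:floor}, we get
\begin{equation}\label{e:compare}
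\prod_{k<j\le n-k}\frac{\lambda_j(H')}{\lambda_j(H)}\le(1+\theta)^n\exp\left(\frac{\tr F}{\theta^2c}\right)\le e^{2\theta n}.
\end{equation}

Combining \eqref{e:reduce}, \eqref{e:extreme}, \eqref{e:middle} and \eqref{e:compare} yields
\[
D^*\ge e^{-5\theta n}\left(\frac{\theta^6}{64e}\right)^{2\theta n}\prod_ir_i^2,
\]
which is at least $e^{-\eps n}\prod_ir_i^2$ if $\theta$ is small enough.
\end{proof}

\subsection{From a large determinant to a common point}

The bound in the next proposition is essentially a ratio of two volumes: that of a $d$-simplex with determinant one and that of a $d$-ball of radius $R_i$.

\begin{proposition}\label{p:local}
Let $0<\eps<1/2$ and $W\ge1$, and let $n$ be large in terms of $\eps$ and $W$. Let $\nu_1,\dots,\nu_n$ be probability measures on $WB$ such that
\begin{enumerate}[{\rm(a)}]
\item $\supp\nu_i$ lies in a ball of radius $R_i\ge1/W$;
\item $D(\Sigma(\nu_1),\dots,\Sigma(\nu_n))\ge e^{-\eps n}$;
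\item $\langle u,x\rangle^2\le n^5\bigl(u^T\Sigma(\nu_i)u+e^{-n^2}\bigr)$ for all $x\in\supp\nu_i$ and all unit vectors $u$.
\end{enumerate}
Then there are sets $Y_i\subseteq\supp\nu_i$ with
\[
\nu_i(Y_i)\ge\zeta_i:=\frac{e^{-5\eps n}}{d!\,\beta_dR_i^d}
\]
and a vector that is a positive linear combination of $y_1,\dots,y_n$ for every choice of $y_i\in Y_i$.
\end{proposition}

\begin{proof}
All asymptotic estimates in this proof are uniform once $\eps$ and $W$ are fixed. Choose a random matrix $V$ with columns $v_1,\dots,v_n$, with probability proportional to $(\det V)^2\prod_i\nu_i(v_i)$. It is always invertible. Call $V$ \emph{good} if $|\det V|\ge\frac12e^{-\eps n/2}$. By (b), $V$ is good with probability at least $3/4$.

\smallskip
\emph{Step 1: random cells.} Let $L:=3\ln n$. Consider the $d$-simplex
\[
S_i:=\Bigl\{t\in[0,\infty)^n:t_i=0,\ \sum_jt_j\le1-\eps\Bigr\}.
\]
All nonzero coordinates of its centroid $o_i$ equal $(1-\eps)/n$. Put
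\[
\Omega_i:=\{t\in S_i:\|t\|_\infty\le L/n,\ |V(t-o_i)|\le\eps/W\}.
\]
It is essential that $\Omega_i$ and $V\Omega_i$ do not depend on the column $v_i$.

If $t$ is uniform in $S_i$, then $\Pr(t_j>L/n)\le(1-L/n)^d\le n^{-2}$. The covariance matrix of $(t_j)_{j\ne i}$ is $\frac{(1-\eps)^2}{n(n+1)}(I-\frac1n\one\one^T)\preceq n^{-2}I$, so $\E|V(t-o_i)|^2\le W^2/n$. By Markov's inequality,
\begin{equation}\label{e:omega}
\Vol_d(\Omega_i)\ge(1-O(1/n))\Vol_d(S_i)\ge\frac{e^{-2\eps n}}{2\,d!}.
\end{equation}
Given $V$, choose $s_i\in\Omega_i$ uniformly and independently for $i\in[n]$.

Let $h_i(y)$ be the distance from $y$ to the hyperplane spanned by the $v_j$, $j\ne i$. If $h_i(y)>0$, let $\pi_i(y):=\sigma y$, where $\sigma\in(e^{-1/n},1]$ is the unique number for which $n\ln h_i(\sigma y)$ is an integer. Thus $\pi_i$ moves points radially onto a discrete family of hyperplanes parallel to $V\Omega_i$. It moves points of $WB$ by at most $W/n$, and it does not depend on $v_i$ either. Define
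\[
Z_i(w):=\{y\in\supp\nu_i:h_i(y)>0,\ w\in\pi_i(y)+V\Omega_i\},\qquad Z_i:=Z_i\bigl(\pi_i(v_i)+Vs_i\bigr).
\]

\emph{Step 2: the cells are heavy.} We claim that for each $i$,
\begin{equation}\label{e:heavy}
\Pr\bigl(V\text{ is good and }\nu_i(Z_i)<2\zeta_i\bigr)=o(1/n).
\end{equation}
Condition on the columns $v_j$, $j\ne i$. Let $\omega\le W^d$ be the $d$-volume of the parallelepiped they span, so that $|\det V|=\omega h_i(v_i)$. If $V$ is good, then
\[
\omega\ge\frac{e^{-\eps n/2}}{2W}\qquad\text{and}\qquad h_i(v_i)\ge h_{\min}:=\frac{e^{-\eps n/2}}{2W^d}.
\]
So we may assume the first inequality, and we need only consider values of $v_i$ in the set $A:=\{x\in\supp\nu_i:h_i(x)\ge h_{\min}\}$. Since $h_{\min}^2\ge2n^5e^{-n^2}$, assumption (c) gives $h_i(x)^2\le2n^5\int h_i^2\,d\nu_i$ for $x\in A$. Hence, for $x\in A$, the conditional probability that $v_i=x$ is
\[
\frac{h_i(x)^2\nu_i(x)}{\int h_i^2\,d\nu_i}\le2n^5\nu_i(x).
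\]

Let $\Gamma:=\bigcup_{x\in A}(\pi_i(x)+V\Omega_i)$. This set lies in a ball of radius $R_i+W/n+\eps/W\le(1+2\eps)R_i$. It also lies in $O(n\ln(W/h_{\min}))=O(n^2)$ hyperplanes. Thus $\Vol_d(\Gamma)\le O(n^2)e^{2\eps n}\beta_dR_i^d$. Let $\Gamma':=\{w\in\Gamma:\nu_i(Z_i(w))<2\zeta_i\}$. Given $v_i=x$, the point $\pi_i(v_i)+Vs_i$ is uniform in $\pi_i(x)+V\Omega_i$. So the conditional probability of the event in~\eqref{e:heavy} is at most
\begin{align*}
2n^5\sum_{x\in A}\nu_i(x)\frac{\Vol_d\bigl(\Gamma'\cap(\pi_i(x)+V\Omega_i)\bigr)}{\omega\Vol_d(\Omega_i)}
&\le\frac{2n^5}{\omega\Vol_d(\Omega_i)}\int_{\Gamma'}\nu_i(Z_i(w))\,dw\\
&\le\frac{4n^5\zeta_i\Vol_d(\Gamma)}{\omega\Vol_d(\Omega_i)}=O(n^7)\,e^{-\eps n/2}.
\end{align*}
This proves~\eqref{e:heavy}.

\smallskip
\emph{Step 3: undoing the random shifts.} Let $e_1,\dots,e_n$ be the standard basis. Write $\pi_i(v_i)=\sigma_iv_i$, and let $m_i$ be the centroid of $\Omega_i$. Let $G$ be the matrix with columns $Ge_j:=(s_j-m_j)/\sigma_j$, and put $\Phi:=(I-G)V^{-1}$. For each $y\in Z_i$ there is a unique $t=t(y)\in\Omega_i$ with $\pi_i(y)=V(\sigma_ie_i+s_i-t)$. Then
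\begin{equation}\label{e:image}
\Phi\pi_i(y)=\sigma_ie_i+m_i-t-G(s_i-t).
\end{equation}
Let $Y_i$ consist of those $y\in Z_i$ for which $\|G(s_i-t(y))\|_\infty\le n^{-4/3}$.

Condition on $V$ and $s_i$. This fixes $Z_i$ and all the vectors $t(y)$. The columns $Ge_j$, $j\ne i$, remain independent with mean zero, and the $i$th coordinate of $s_i-t(y)$ vanishes. So each coordinate of $G(s_i-t(y))$ is a sum of $d$ independent variables with mean zero, each of absolute value at most $2L^2/n^2$. By Hoeffding's inequality, a given $y\in Z_i$ is missing from $Y_i$ with probability at most
\[
2n\exp\left(-\frac{n^{1/3}}{8L^4}\right)=o(1/n).
\]
By Markov's inequality, $\nu_i(Y_i)\ge\nu_i(Z_i)/2$ with probability $1-o(1/n)$. Together with~\eqref{e:heavy}, this shows that with probability at least $3/4-o(1)$ we have $\nu_i(Y_i)\ge\zeta_i$ for all $i$. Fix such an outcome.

\smallskip
\emph{Step 4: the common point.} By the first inequality in~\eqref{e:omega}, each coordinate of $m_i$ is at most $(1-\eps+o(1))/n$, and the coordinates of $m_i$ add up to at least $1-\eps-o(1)$. Let $y\in Y_i$ and $z:=\Phi\pi_i(y)$. In~\eqref{e:image}, the coordinates of $t$ are nonnegative and add up to at most $1-\eps$. Therefore
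\[
nz_k\le1-\eps+o(1)\quad\text{for }k\ne i,\qquad n\bar z\ge\sigma_i-o(1)-n^{-1/3}=1-o(1).
\]
So $z\in\mathcal K_i$ for large $n$. As $y$ is a positive multiple of $\pi_i(y)$, we get $\Phi(Y_i)\subseteq\mathcal K_i$, and Lemma~\ref{l:sufficient} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}(2)}\label{ss:proof}

The last ingredient is the existence of a radial isotropic position.

\begin{theorem}[Forster~\cite{forster}]\label{t:forster}
Let $X\subset\R^n$ be a finite set of at least $n$ vectors, any $n$ of which are linearly independent. Then there is an invertible matrix $T$ such that
\[
\sum_{x\in X}\frac{(Tx)(Tx)^T}{|Tx|^2}=\frac{|X|}n\,I.
\]
\end{theorem}

Fix $\eps\in(0,1/2)$. Take $\eta$ from Proposition~\ref{p:det} and put $W:=2/\eta$. Let $n$ be large enough for Lemma~\ref{l:clusters} and Propositions~\ref{p:det} and~\ref{p:local}. This requirement depends only on $\eps$.

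Let $X_1,\dots,X_n\subset\R^d$ be $N$-element sets. Assume first that they are disjoint and that any $n$ points of their union are affinely independent. Apply Theorem~\ref{t:forster} to the $nN$ vectors $(x,1)\in\R^n$. Let $\mu_i$ be the uniform measure on the unit vectors $T(x,1)/|T(x,1)|$, $x\in X_i$. Then $\sum_i\Sigma(\mu_i)=I$ and $\tr\Sigma(\mu_i)=1$.

Lemma~\ref{l:clusters} applied to $\mu_i$ gives clusters, a number $r_i$ and a set $U_i$. Let $\F_i$ be the family of the measures $(\mu_i)_C$, and let $M_i:=\sum_C\mu_i(C)\Sigma((\mu_i)_C)$, where $C$ runs over the clusters. By Lemma~\ref{l:clusters}(i), the matrices $M_i$ are balanced. By Lemma~\ref{l:clusters}(iii), assumption (a) of Proposition~\ref{p:det} holds too. That proposition selects one cluster $C_i$ for each $i$. Let $\nu_i$ be the image of $(\mu_i)_{C_i}$ under $x\mapsto x/r_i$. Then
\[
D(\Sigma(\nu_1),\dots,\Sigma(\nu_n))\ge e^{-\eps n}.
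\]
The support of $\nu_i$ lies in $WB$ and in a ball of radius $R_i:=\eta/r_i\ge1/W$. Assumption (c) of Proposition~\ref{p:local} follows from Lemma~\ref{l:clusters}(iv), as $e^{-2n^2}/\eta^2\le e^{-n^2}$ for large $n$.

Proposition~\ref{p:local} now gives subsets of the supports and a vector $q$. Let $Y_i\subseteq X_i$ be the corresponding sets of original points. By Lemma~\ref{l:clusters}(ii),
\begin{equation}\label{e:final}
\frac{|Y_i|}N\ge n^{-4}R_i^{\,n}\cdot\frac{e^{-5\eps n}}{d!\,\beta_dR_i^d}\ge\frac{\eta}{2n^4}\cdot\frac{e^{-5\eps n}}{d!\,\beta_d}.
\end{equation}
For every choice of $y_i\in Y_i$, the vector $T^{-1}q$ is a positive combination of the vectors $(y_i,1)$. Hence it is a positive multiple of a vector $(p,1)$, and $p$ lies in all $(Y_1,\dots,Y_n)$-simplices.

For arbitrary sets $X_i$, take a sequence of perturbations that satisfy our assumption and converge to the given sets. Along a subsequence, the indices of the selected points are constant and the common points converge. The limit point lies in all simplices determined by the limit sets. So~\eqref{e:final} can be achieved for every input.

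Stirling's formula gives
\[
\frac1{d!\,\beta_d}=\frac{\Gamma(d/2+1)}{d!\,\pi^{d/2}}=\frac{1+o(1)}{\sqrt2}\left(\frac e{2\pi d}\right)^{d/2}.
\]
Since $\eps$ was arbitrary, Theorem~\ref{t:main}(2) follows from~\eqref{e:final}.\qed

\section{Measure version}\label{s:measure}

\subsection{Proof of Corollary~\ref{c:measure}}

Choose $N$-element sets $X_{i,N}$ whose uniform measures $\mu_{i,N}$ converge weakly to $\mu_i$, for instance slightly perturbed random samples. Theorem~\ref{t:pach} with the constant $\csup_d$ gives subsets $Y_{i,N}$ and common points $p_N$. Let $\tau_{i,N}$ be the restriction of $\mu_{i,N}$ to $Y_{i,N}$.

The measures $\mu_{i,N}$ form a tight family. Hence some fixed ball meets all the sets $Y_{i,N}$, and so it contains all the points $p_N$. Pass to a subsequence along which $p_N\to p$ and each $\tau_{i,N}$ converges weakly to a measure $\tau_i$. Then $\tau_i\le\mu_i$ and $\tau_i(\R^d)\ge\csup_d$, so $Z_i:=\supp\tau_i$ satisfies $\mu_i(Z_i)\ge\csup_d$. Along this subsequence, every point of $Z_i$ is a limit of points of $Y_{i,N}$. Therefore $p$ lies in all $(Z_1,\dots,Z_{d+1})$-simplices.\qed

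\subsection{Final remark}

By Rogers' formula, Theorem~\ref{t:main} can be restated as
\[
e^{-o(d)}\rho_d\le\csup_d\le(\sqrt{2e}+o(1))\rho_d.
\]
We do not know whether the factor $e^{-o(d)}$ can be replaced by an inverse polynomial in $d$. Question~7 of~\cite{kkppt} asks whether every simplex has a solid angle at most $\rho_d$; see~\cite{ak} for low dimensions. Theorem~\ref{t:angle} confirms this up to a constant factor, but it does not settle the exact inequality.

\end{document}
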